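# Siegel modular forms modulo $p$: dimension and structure of the Hecke algebra

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every degree $g\ge 2$, every prime $p$ and every level $\Gamma_0(N)$ prime to $p$, each local component of the Hecke algebra of scalar-valued Siegel cusp forms mod $p$ has Krull dimension $g(g+1)$. It is a power series ring when the residual representation is absolutely irreducible and unobstructed. For $p=2$ and $N=1$, the Eisenstein component of the $2$-adic Hecke algebra is the completed trace ring of a pair of elements of $\mathrm{SO}_{2g+1}$, the first being an odd involution. This extends the theorem of Nicolas and Serre to every degree.

## 1. Notation

Fix $g\ge2$, a prime $p$, and an integer $N\ge1$ prime to $p$. Put
$$G=\mathrm{Sp}_{2g},\qquad n=2g+1,\qquad d=g(g+1).$$
Let $\Sigma$ be the set of primes dividing $Np$. Let $G_\Sigma$ be the Galois group of the maximal extension of $\mathbf Q$ unramified outside $\Sigma\cup\{\infty\}$, and $c\in G_\Sigma$ a complex conjugation. We identify $\mathbf C$ with $\mathbf C_p$, whose ring of integers is $\mathcal O$, and put $W=W(\overline{\mathbf F}_p)\subset\mathcal O$.

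Let $K=G(\mathbf Z_p)$, with congruence subgroups $K(p^i)$ and $K_0(p^i)$. Let $K^p\subset G(\mathbf A_f^p)$ be the group defining $\Gamma_0(N)$. A *pair* $(J,\xi)$ consists of an open subgroup $J\subset K$ containing $-1$ and a finite order character $\xi$ of $J/\{\pm1\}$. We write $S_k(J,\xi)$ for the space of scalar-valued cusp forms of weight $k$ which are fixed by $K^p$ and transform by $\xi$ under $J$. Weights of cusp forms are always taken $>g$.

Let $\mathcal H$ be the tensor product of the spherical Hecke algebras of the $G(\mathbf Q_\ell)$, $\ell\notin\Sigma$, with coefficients in $\mathbf Z_p$. It is generated by the coefficients of the characteristic polynomials of the Satake parameters $s_\ell\in\mathrm{SO}_n$. An *eigensystem* is a character $\lambda$ of $\mathcal H$ occurring in some $S_k(J,\xi)$.

## 2. The algebras $A$ and $\mathbb T$

Let $L_k$ be the module of cusp forms of weight $k$ on $\Gamma_0(N)$ with Fourier coefficients in $\mathbf Z_p$. Define $\mathbb T$ and $A$ as the closures of the images of $\mathcal H$ in
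$$\prod_k\mathrm{End}(L_k)\qquad\text{and}\qquad\prod_k\mathrm{End}(L_k/pL_k).$$
Then $A=\mathbb T/\mathfrak a$ for an ideal $\mathfrak a$ containing $p$. These two profinite rings have the same open maximal ideals $\mathfrak m$, and are the products of their local components $\mathbb T_{\mathfrak m}$ and $A_{\mathfrak m}$. Our results on them are Theorems 8.1, 9.1 and 10.2.

We use the following known facts about an eigensystem $\lambda$ of weight $k$. They rest on Arthur's classification [Ar], whose remaining ingredients are supplied by [A+] and [HD].

**(a)** ([Ar, Th. 1.5.1, 1.5.2].) The Satake parameters of $\lambda$ are those of a formal sum $\psi=\boxplus\,\tau_i[d_i]$ of degree $n$. The summands are distinct, and the $\tau_i$ are self-dual unitary cuspidal representations of general linear groups. If all $d_i=1$, the part of the cuspidal spectrum of $G$ which is unramified outside $\Sigma$ and belongs to $\lambda$ has length bounded in terms of $g$ and $\Sigma$.

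**(b)** ([Mo], [Xu].) Let $\pi$ be a cuspidal representation belonging to $\lambda$, and $v$ a prime. The semisimple representation of the Weil group defined by $\psi_v$ is the semisimplified Langlands parameter of $\pi_v$. The latter is compatible with parabolic induction.

**(c)** ([B+, Th. 2.1.1], [Ca], [BC], [CL].) There is a semisimple representation
$$\rho_\lambda:G_\Sigma\to\mathrm{SO}_n(\overline{\mathbf Q}_p),\qquad \operatorname{tr}\rho_\lambda(c)=(-1)^g,$$
whose Weil–Deligne representations at all primes are those given by $\psi$. It is de Rham at $p$, with weights $0,\pm(k-1),\dots,\pm(k-g)$.

**Proposition 2.1.** *The ring $\mathbb T_{\mathfrak m}$ is noetherian and has no $p$-torsion.*

*Proof.* The Hecke operators are semisimple, so $\mathbb T_{\mathfrak m}$ is a compact subring of a product of copies of $\mathcal O$. By Chebotarev's theorem, the $\rho_\lambda$ define a continuous determinant of $G_\Sigma$ with values in $\mathbb T_{\mathfrak m}$, whose coefficients generate this ring topologically. Hence $\mathbb T_{\mathfrak m}$ is a quotient of the universal deformation ring of the residual determinant, which is noetherian [Ch1]. ∎

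## 3. Restriction to a supersingular orbit

**Lemma 3.1.** *Let $Z_0$ be a point of the Siegel half-space whose stabilizer in $G(\mathbf Z)$ is $\{\pm1\}$. There is an even $k_0$ such that, for every pair $(J,\xi)$, the space $S_{k_0}(J,\xi)$ has dimension $\ge[K:J]$ and has no common zero on $G(\mathbf Z)Z_0$.*

*Proof.* By induction of representations, these are the cusp forms on $G(\mathbf Z)$ with values in a unitary representation $\sigma$ of dimension $\ge [K:J]$. Let $\varphi$ be the multiple of $\det(Z-\overline{Z}_0)^{-k}$ with $\varphi(Z_0)=1$. For even $k>2g$ and $v\in\sigma$, the series
$$P_v=\sum_{\gamma\in G(\mathbf Z)/\pm1}(\varphi|_k\gamma)\,\sigma(\gamma)^{-1}v$$
converges absolutely to a cusp form [Kl, §6]. We have $|(\varphi|_k\gamma)(Z_0)|=r_\gamma^k$, with $r_\gamma<1$ for $\gamma\neq\pm1$. For $k$ large, $\sum_{\gamma\ne\pm1}r_\gamma^k<1$. The map $v\mapsto P_v(Z_0)$ is then bijective for every $\sigma$. ∎

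Let $E$ be a supersingular elliptic curve over $\overline{\mathbf F}_p$, and give $E^g$ the product polarization. Its quasi-isogenies preserving the polarization form a simply connected $\mathbf Q$-group $I$. The group $I(\mathbf R)$ is compact, and $I(\mathbf A_f^p)=G(\mathbf A_f^p)$. Put
$$Y=I(\mathbf Q)\backslash I(\mathbf A_f)/K^p.$$
This is a profinite set. Since $g\geq2$, the group $I(\mathbf Q_p)$ is not compact. By strong approximation, **it acts transitively on $Y$**. Let $C(Y)$ be the Banach algebra of continuous functions $Y\to\mathbf C_p$. The actions of $\mathcal H$ and $I(\mathbf Q_p)$ on it commute.

Let $I_0\subset I(\mathbf Q_p)$ be the automorphism group of the polarized group $E^g[p^\infty]$. Choose a polarized lift $\mathcal X$ of $E^g[p^\infty]$ to $W$ whose Hodge filtration is a generic point of the Lagrangian Grassmannian over $\mathbf Q_{p^2}$. Such a lift exists because the period map is étale [RZ, Ch. 5] and $W[1/p]$ has infinite transcendence degree over $\mathbf Q_p$. The group $I_0$ acts on the isocrystal through $G(\mathbf Q_{p^2})$, and an element fixing a generic Lagrangian fixes all of them. So only $\pm1$ preserve this filtration. Fix a symplectic basis of the Tate module of $\mathcal X$ and a basis of $\det\omega_{\mathcal X}$.

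By weak approximation, each $y\in Y$ is represented by some $(u,x)\in I_0\times G(\mathbf A_f^p)$. Glue $\mathcal X$ to $E^g$ by means of $u$. The Serre–Tate theorem gives a principally polarized abelian scheme over $W$. It has a level structure away from $p$ given by $x$, and it inherits from $\mathcal X$ a full level structure at $p$ and an invariant $g$-form. Up to prime-to-$p$ isogeny, these data depend only on $y$. We may therefore evaluate at $y$ every modular form fixed by $K^p$.

**Lemma 3.2.** *Evaluation takes values in $C(Y)$. It is multiplicative, $\mathcal H$-equivariant, and injective in each weight. The modular forms on $\Gamma_0(N)$ span a dense subalgebra of $C(Y)$.*

*Proof.* Multiplicativity and equivariance follow from the construction. The points obtained include a full prime-to-$p$ Hecke orbit, which is dense for the complex topology. This gives injectivity.

Let $\mathcal D$ be the universal deformation ring of the polarized group $E^g[p^\infty]$, and fix $b$ and $i$. By rigidity, every $u\in I_0$ close enough to $1$ lifts to an automorphism of the universal group over $\mathcal D/\mathfrak m_{\mathcal D}^b$ which is the identity on the $p^i$-torsion. Thus $I_0$ acts continuously on the Hodge bundle and on the finite $\mathcal D$-algebra classifying $2g$-tuples of $p^i$-torsion points. The level structures form an open and closed part of its generic fibre. This gives continuity.

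If two points $(u,x)$ and $(u',x')$ are not separated by forms on $\Gamma_0(N)$, their abelian varieties with $K^p$-level structure are isomorphic. The isomorphism reduces to some $\gamma\in I(\mathbf Q)\cap I_0$ and induces $\pm1$ on $\mathcal X$. As $-1\in K^p$, we may take this sign to be $+$. Then $u'=\gamma u$ and $x'\in\gamma xK^p$, so the two points coincide in $Y$. The $p$-adic Stone–Weierstrass theorem now gives density. ∎

The same argument shows that these polarized abelian varieties have no automorphisms other than $\pm1$.

**Proposition 3.3.** *The algebra $\mathbb T$ acts faithfully on $C(Y)$. For every pair $(J,\xi)$, it acts continuously on each $S_k(J,\xi)$, and faithfully on their sum.*

*Proof.* By Lemma 3.2, the closure of $\sum_kS_k(J,\xi)$ is an ideal of $C(Y)$. By Lemma 3.1 it has no common zero, so it equals $C(Y)$.

Let $\mathbb T'$ be the closure of $\mathcal H$ in the product of the finite rings $\mathrm{End}\,C(Y/I',\mathbf Z/p^b)$, where $I'\subset I_0$ is open and $b\ge1$. This compact ring acts faithfully on $C(Y)$, and $t\mapsto tw$ is continuous for each $w$. It therefore preserves each $S_k(J,\xi)$, and by density it acts faithfully on their sum. Taking $(J,\xi)=(K,1)$ gives $\mathbb T'=\mathbb T$. ∎

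From now on we fix $\mathfrak m$, and let $e\in\mathbb T$ be the corresponding idempotent.

**Proposition 3.4.** *There are modular forms $f_1,\dots,f_r$ on $\Gamma_0(N)$ such that the map*
$$\phi\longmapsto\big(e(f_1\phi),\dots,e(f_r\phi)\big)$$
*is injective on $S_k(J,\xi)$, for every $k$ and every pair $(J,\xi)$.*

*Proof.* The idempotent $e$ is nonzero on $C(Y,\mathbf F_p)$. So there are an open pro-$p$ subgroup $I'\subset I_0$ and an $I'$-orbit $\Omega$ with $e1_\Omega\ne0$ mod $p$. The kernel of $e$ on $C(\Omega,\overline{\mathbf F}_p)$ is $I'$-stable. If it were nonzero, it would contain a nonzero $I'$-invariant function, hence $1_\Omega$. It is therefore zero, and $e$ preserves the norm of every function supported in $\Omega$.

The same holds for the translates of $\Omega$ by $I(\mathbf Q_p)$. Finitely many of them, say the $\Omega_a$, cover $Y$. Choose finite sums $F_a$ of modular forms on $\Gamma_0(N)$ with $\|F_a-1_{\Omega_a}\|<1$. If $\phi\neq0$ attains its norm on $\Omega_a$, then $\|e(F_a\phi)\|=\|\phi\|$. Take for the $f_i$ the homogeneous components of the $F_a$. ∎

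*Remark.* Restriction to supersingular points goes back to Serre [Se], and to Ghitza [Gh] for Siegel forms. The evaluation map used here, and its use to compare Hecke algebras, are adapted from Howe's work for $g=1$ [Ho]. Density of forms of a fixed type was proved for definite unitary groups by Emerton and Paškūnas [EP].

## 4. Forms of level $Np^i$

**Proposition 4.1.** *If $\lambda$ occurs in a space of cusp forms on $\Gamma_0(Np^i)$, then $\lambda(\mathfrak a)\subset p\mathcal O$.*

*Proof.* This space has a basis with integral Fourier coefficients [Sh]. So it suffices to show that $\mathfrak a$ kills the reduction $\overline F$ of any such form $F$ with coefficients in $\mathbf Z_p$. Let $k$ be its weight, and let $N'\ge3$ be a multiple of $N$ prime to $p$.

We first recall why $F$ is a $p$-adic form of level $N'$; see [FC, Ch. V] and [Hi, §3]. On the formal ordinary locus of a toroidal compactification of level $N'$, evaluate $F$ at the multiplicative part of the $p^i$-torsion. This gives a cuspidal section of $\omega^k$ with the same expansion as $F$. It is integral by the expansion principle. Its reduction, multiplied by a large power of the Hasse invariant, extends and lifts to a cusp form $F_1$ on $\Gamma(N')$ over $W$. The weight of $F_1$ is $\equiv k$ mod $p-1$, and its expansion reduces to $\overline F$.

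The reduction of $F_1$ is invariant under $\Delta=\Gamma_0(N)/\Gamma(N')$. Let $P$ be a Sylow $p$-subgroup of $\Delta$, and put
$$F_2=[\Delta:P]^{-1}\sum_{\delta\in P\backslash\Delta}\ \prod_{\gamma\in P}F_1|\gamma\delta .$$
This is a cusp form on $\Gamma_0(N)$ over $W$, with reduction $\overline F^{\,|P|}$. Hence $\mathfrak a$ kills $\overline F^{\,|P|}$. The action of $\mathcal H$ on expansions mod $p$ depends only on the weight mod $p-1$, and commutes with $p$-th powers. By continuity, $\mathfrak a$ kills $\overline F$. ∎

## 5. Some principal series of $G(\mathbf Q_p)$

Let $q=p^j$, with $j$ large. Constants denoted by $C$, or implied by $\ll$ and $\asymp$, do not depend on $j$.

Let $T$ be the diagonal torus of $G$, and $U,\overline U$ opposite maximal unipotent subgroups normalized by $T$, with root subgroups $x_\alpha$. Put $T_0=T(\mathbf Z_p)=(\mathbf Z_p^\times)^g$.

Let $X(q)$ be the set of characters $\chi=(\chi_1,\dots,\chi_g)$ of $T_0$ such that $\chi_i$ is trivial on roots of unity and has conductor $p^{j+1-i}$. This set is Galois-stable, and $|X(q)|\asymp q^g$. For $\chi\in X(q)$, the $n$ characters $1,\chi_i^{\pm1}$ are distinct. The conductor $p^{c_\alpha}$ of $\chi\circ\alpha^\vee$ satisfies $j-g<c_\alpha\le j$.

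Put $a=\lceil2j/5\rceil$. Call an integer-valued function $f$ on the roots *admissible* if
$$a\le f(\alpha)\le2a,\qquad f(\alpha)+f(-\alpha)=c_\alpha .$$
Let $J_f$ be generated by $T_0$ and the $x_\alpha(p^{f(\alpha)}\mathbf Z_p)$. Since $K(p^a)/K(p^{2a})$ is abelian, $J_f=\overline U_fT_0U_f$, where $U_f$ and $\overline U_f$ are the products of these root subgroups.

The formula $\bar utu\mapsto\chi(t)$ defines a character of $J_f$, again denoted by $\chi$. To see this, let $u\in U_f$ and $\bar u\in\overline U_f$ have root coordinates $u_\alpha$ and $u_{-\alpha}$. The $T$-component of $u\bar u$ is given by integral power series in these coordinates, invariant under conjugation by $T$. It is therefore congruent to $\prod_{\alpha>0}\alpha^\vee(1+u_\alpha u_{-\alpha})$ mod $p^{3a}$. As $3a\ge j$, it is killed by $\chi$.

We put $J_\chi=J_f$, where $f(-\alpha)=\lfloor j/2\rfloor+1$ for $\alpha>0$. Then $[K:J_\chi]\asymp q^{g^2}$, and $\chi$ is trivial on $K(q)\subset J_\chi$.

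**Lemma 5.1.** *For every smooth representation $\pi$ of $G(\mathbf Q_p)$, the eigenspace $\pi^{J_\chi,\chi}$ injects into the Jacquet module $\pi_U$.*

*Proof.* Let $f,f'$ be admissible and equal away from $\pm\beta$, where $\beta>0$ and $f'(\beta)=f(\beta)-1$. Averaging over $U_{f'}$ sends $v\in\pi^{J_f,\chi}$ to
$$p^{-1}\sum_{s=0}^{p-1}x_\beta(sp^{f(\beta)-1})v\ \in\ \pi^{J_{f'},\chi}.$$
A computation in $\mathrm{SL}_2$ shows that $x_{-\beta}(p^{f(-\beta)})$ multiplies the term of index $s$ by $\chi\beta^\vee(1-sp^{c_\beta-1})$. These $p$ scalars are distinct, so the averaging map is injective.

Let $z=\nu(p)$, where $\nu$ is a fixed strictly dominant cocharacter. For $j$ large, a sequence of such steps leads from $J_\chi=J_f$ to $z^{-1}J_fz$. Conjugating by $z$ and iterating, we find that averaging over $z^{-b}U_fz^b$ is injective on $\pi^{J_\chi,\chi}$ for all $b\ge0$. These groups exhaust $U(\mathbf Q_p)$. ∎

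**Proposition 5.2.** *Let $\pi$ be irreducible, with $\pi^{J_\chi,\chi}\ne0$. Then:*

*i) $\pi$ embeds in the representation induced from an extension $\tilde\chi$ of $\chi$ to $T(\mathbf Q_p)$;*

*ii) $\sum_{\chi'\in X(q)}\dim\pi^{J_{\chi'},\chi'}\le2^gg!$;*

*iii) $\pi$ has a nonzero vector fixed by $K_0(p^i)$, for some $i$.*

*Proof.* The lemma and Frobenius reciprocity give i). Then $\dim\pi_U\le2^gg!$, which gives ii).

The Weyl conjugates of $\chi$ are distinct. By the lemma, the $(J_\chi,\chi)$-eigenspace of the (unnormalized) induced representation is thus a line. It is spanned by the function $\phi$ supported on $TU\overline U_f$ with $\phi(tu\bar u)=\tilde\chi(t)$. So $\phi\in\pi$.

Let $\theta$ be conjugation by $\begin{pmatrix}0&1_g\\1_g&0\end{pmatrix}$. It inverts $T$ and exchanges $U$ and $\overline U$. Its fixed group $H$ is the stabilizer of two transverse Lagrangians, so it is conjugate in $G(\mathbf Q_p)$ to the standard Levi subgroup $\mathrm{GL}_g$.

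Suppose that $h=tu\bar u\in H$, with $\bar u\in\overline U_f$. The equation $\theta(h)=h$ reads
$$\theta(u)^{-1}\,t^2\,u=\theta(\bar u)\,\bar u^{-1}.$$
Both factors on the right lie in $K(p^{\lfloor j/2\rfloor+1})$, so the $T$-component of their product is $\equiv1$ mod $p^{j+1}$. Each coordinate of $t$ is therefore $\equiv\pm1$ mod $q$, and $\tilde\chi(t)=1$.

Thus $\phi$ takes only the values $0$ and $1$ on $H$, and $\phi(1)=1$. Its average over any compact open subgroup of $H$ is then nonzero. Hence $\pi$ has a nonzero vector fixed by $\mathrm{GL}_g(\mathbf Z_p)$, and by $K(p^{2b})$ for some $b$. The group $\mathrm{GL}_g(\mathbf Z_p)K(p^{2b})$ is conjugate to $K_0(p^{4b})$. ∎

*Remark.* The pairs $(J_\chi,\chi)$ are variants of Roche's types [Ro]. The direct argument above avoids any restriction on $p$.

## 6. The sets of eigensystems $\Lambda(q)$

Fix $k_0$ as in Lemma 3.1, and let $k_1,\dots,k_r$ be the weights of the forms $f_i$ of Proposition 3.4. Let $\Lambda(q)$ be the set of eigensystems occurring in the spaces
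$$S_{k_0+k_i}(J_\chi,\chi),\qquad 1\le i\le r,\quad\chi\in X(q).$$
Let $\Lambda_{\mathfrak m}(q)$ be the subset of those with $\lambda(e)=1$.

The set $\Lambda(q)$ is stable under $\mathrm{Aut}(\mathbf C)$. Indeed, conjugating Fourier coefficients changes the action of $G(\mathbf A_f)$ by conjugation by $\mathrm{diag}(1_g,b1_g)$, for some $b\in\widehat{\mathbf Z}^\times$ [Sh]. This preserves $K^p$, the pairs $(J_\chi,\chi)$, and the spherical double cosets.

Put $K_1=K(p^2)$ and $\Gamma=\Gamma_0(N)\cap\Gamma(p^2)$. The group $\Gamma$ has a finite classifying complex, and $\mathcal H$ acts functorially on $H^*(\Gamma,M)$ for $K_1$-modules $M$. Let $V_k$ be the Weyl module of $G$ over $\mathbf Z_p$ of highest weight $(k-g-1,\dots,k-g-1)$. Cusp forms of weight $k$ embed equivariantly in cohomology with coefficients in $V_k\otimes\mathbf C$ [FC, Ch. VI].

**Proposition 6.1.** *We have $|\Lambda_{\mathfrak m}(q)|\asymp|\Lambda(q)|\asymp q^d$. The parameter of each $\lambda\in\Lambda(q)$ is a sum $\Pi_\lambda=\boxplus\,\tau_i$ of distinct self-dual cuspidal representations, of analytic conductor $\le q^C$.*

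*Proof.* By (b) and Proposition 5.2, inertia at $p$ acts in the parameter through the distinct characters $1,\chi_i^{\pm1}$. So all $d_i=1$, and the conductor at $p$ is $\le q^C$. At primes dividing $N$ only finitely many Bernstein components occur, so the conductor there is bounded, again by (b). The infinitesimal characters lie in a finite set.

By (a), Proposition 5.2 ii), and uniform admissibility at the primes dividing $N$, each $\lambda$ has bounded total multiplicity in our spaces. Lemma 3.1 and Proposition 3.4 give
$$\sum_{\chi,i}\dim eS_{k_0+k_i}(J_\chi,\chi)\ \ge\ \sum_\chi[K:J_\chi]\ \gg\ q^{g+g^2}.$$
In the other direction, $S_k(J_\chi,\chi)$ embeds in the cohomology of $\Gamma$ with coefficients in a representation of dimension $[K:J_\chi]\operatorname{rank}V_k$. Its dimension is therefore $\ll q^{g^2}$. ∎

**Proposition 6.2.** *There is an integer $C_0$ such that every $\lambda\in\Lambda_{\mathfrak m}(q)$ maps both $\mathfrak a$ and $\mathfrak m^{C_0q}$ into $p\mathcal O$.*

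*Proof.* For $\mathfrak a$, combine Propositions 4.1 and 5.2 iii).

The maximal ideal of $\mathbb T_{\mathfrak m}$ is generated by finitely many elements $t\in\mathcal H$. It suffices to prove that $v_p(\lambda(t))\gg1/q$ for each of them. Lift the characteristic polynomial of $t$ on $H^*(\Gamma,\mathbf F_p)$ to $X^bQ(X)\in\mathbf Z_p[X]$, with $Q(0)$ a unit. Put $u=t^bQ(t)$.

By Shapiro's lemma, $\lambda$ occurs in $H^*(\Gamma,M)\otimes\mathbf C_p$, where $M=V_k\otimes\mathbf Z_p[K_1/K(q)]$. The group $K_1$ is uniform, so the augmentation ideal of $\mathbf F_p[K_1/K(q)]$ has nilpotence index at most $Cq$ [La]. Thus $M/pM$ has a filtration of length at most $Cq$ whose quotients are trivial $K_1$-modules.

It follows that $u^{Cq}$ kills $H^*(\Gamma,M/pM)$, and so maps $H^*(\Gamma,M)$ into $pH^*(\Gamma,M)$. Therefore $b\,v_p(\lambda(t))=v_p(\lambda(u))\ge1/(Cq)$. ∎

## 7. Linear independence on Hecke operators of small degree

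Let $\mu=(\mu_\ell)_{\ell\notin\Sigma}$ be a family of partitions with at most $n$ parts, almost all empty. Put $\|\mu\|=\prod\ell^{|\mu_\ell|}$. Let $t_\mu\in\mathcal H$ be the product of the Schur polynomials of index $\mu_\ell$ in the $s_\ell$.

For $\lambda\in\Lambda(q)$, the number $\lambda(t_\mu)$ is real, and its absolute value is at most $\|\mu\|^C$. Moreover, $\|\mu\|^C\lambda(t_\mu)$ is an algebraic integer for a suitable integer $C$. This follows from the action on integral Fourier expansions of level $Np^i$, since the weights are bounded.

**Proposition 7.1.** *The matrix $(\lambda(t_\mu))$, where $\lambda\in\Lambda(q)$ and $\|\mu\|\le q^C$, has rank $|\Lambda(q)|$ if $C$ is large enough.*

*Proof.* We omit from all $L$-functions the factors at $\Sigma\cup\{\infty\}$. Cauchy's identity gives
$$L(s,\Pi_\lambda\times\Pi_{\lambda'})=\sum_\mu\lambda(t_\mu)\lambda'(t_\mu)\|\mu\|^{-s}.$$
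Let $\tau,\tau'$ be cuspidal constituents of any of the $\Pi_\lambda$. In the half-plane $\Re s\ge1/(2n)$, the function $L(s,\tau\times\tau')$ is holomorphic, except for a simple pole at $1$ when $\tau=\tau'$. There the convexity bound gives
$$|(s-1)L(s,\tau\times\tau')|\le\big(q(1+|s|)\big)^C.$$

We first show that the leading Laurent coefficient of $L(s,\tau\times\tau')$ at $1$ has absolute value $\ge q^{-C}$. Let $\Pi$ be $\tau$ if $\tau=\tau'$, and $\tau\boxplus\tau'$ otherwise. Let $n'\le 2n$ be its degree. The coefficients $b_m$ of $L(s,\Pi\times\Pi)$ are sums of squares. We have $b_m\ge1$ when $m$ is an $n'$-th power prime to $Np$, as the determinants of the Satake parameters are $\pm1$. We need only the case where $\tau,\tau'$ are constituents of the same $\Pi_\lambda$, so we may assume $n'\le n$.

Fix a nonzero smooth function $w\ge0$ supported in $[1,2]$, with Mellin transform $\hat w$. Shifting the contour gives, for $M$ large,
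$$M^{1/n}\ll\sum b_mw(m/M)=\operatorname{Res}_{s=1}\hat w(s)M^sL(s,\Pi\times\Pi)+O(q^CM^{1/(2n)}).$$
Take for $M$ a large fixed power of $q$, so that the residue is $\ge1$. If $\tau=\tau'$, this is the required bound. Otherwise the pole is at most double, and $L(s,\tau\times\tau')$ occurs squared. The residue is then $L(1,\tau\times\tau')\cdot O(q^CM\log M)$, which gives the bound again.

Now let $\Pi_\lambda$ have $r_\lambda$ constituents. Choose $w_\lambda$ supported in $[1,2]$ with Mellin transform $(s-1)^{r_\lambda-1}\hat w(s)$, and put
$$B_{\lambda\lambda'}=\sum_\mu\lambda(t_\mu)\lambda'(t_\mu)\,w_\lambda(\|\mu\|/M).$$
If $\lambda'\ne\lambda$, the two parameters have fewer than $r_\lambda$ common constituents. The pole at $1$ is then cancelled, and $B_{\lambda\lambda'}=O(q^CM^{1/2})$. If $\lambda'=\lambda$, there is in addition a residue of absolute value $\ge q^{-C}M$.

Since $|\Lambda(q)|\ll q^d$, the matrix $(B_{\lambda\lambda'})$ is strictly diagonally dominant when $M$ is a large fixed power of $q$. It is then invertible, which proves the proposition. ∎

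*Remark.* This use of Rankin–Selberg convolutions follows Duke and Kowalski [DK]. The lower bound at $s=1$ and its proof are due to Brumley [Br].

## 8. The dimension of $A_{\mathfrak m}$

**Theorem 8.1.** *For every $g\geq 2$, $p$, $N$ and $\mathfrak m$, we have*
$$\dim A_{\mathfrak m}=g(g+1),\qquad\dim\mathbb T_{\mathfrak m}=g(g+1)+1.$$

Since $\dim A_{\mathfrak m}\le\dim\mathbb T_{\mathfrak m}-1$, this follows from the next two propositions.

**Proposition 8.2.** *We have $\dim A_{\mathfrak m}\ge d$.*

*Proof.* Put $m=|\Lambda(q)|$ and $m'=|\Lambda_{\mathfrak m}(q)|$. By §7, there are $t_1,\dots,t_m\in\mathcal H$, of the form $\|\mu\|^Ct_\mu$, such that
$$D=\det\big(\lambda(t_i)\big)_{\lambda\in\Lambda(q),\ 1\le i\le m}\ne0,$$
and whose eigenvalues are algebraic integers of absolute value $\le q^C$. The group $\mathrm{Aut}(\mathbf C)$ permutes the rows, so $D^2$ is a nonzero rational integer. As $|D|\le m!\,q^{Cm}$, we get
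$$v_p(D)\le Cjm.\tag{1}$$

Let $\delta=\dim A_{\mathfrak m}$, and let $\mathfrak a\mathbb T_{\mathfrak m}$ be generated by $b$ elements. For $h\ge1$, consider the ideal $\mathfrak b=\mathfrak a^h+\mathfrak m^{C_0qh}$ of $\mathbb T_{\mathfrak m}$. Filtering by powers of $\mathfrak a$, we see that the length $L$ of the $\mathbf Z_p$-module $\mathbb T_{\mathfrak m}/\mathfrak b$ satisfies
$$L\le h^b\operatorname{length}\big(A_{\mathfrak m}/\mathfrak m^{C_0qh}\big)\ll h^b(qh)^\delta.\tag{2}$$

By Proposition 6.2, each $\lambda\in\Lambda_{\mathfrak m}(q)$ maps $\mathfrak b$ into $p^h\mathcal O$. The corresponding $m'$ rows are therefore congruent mod $p^h$ to an integral matrix of rank $\le L$. Expanding $D$ along these rows gives
$$v_p(D)\ge h(m'-L).\tag{3}$$

We have $m'\gg m$. Take $h=C_1j$, with $C_1$ a large fixed integer. Then (1) and (3) force $L\ge m'/2$, and (2) gives
$$q^d\ll j^{\,b+\delta}q^\delta .$$
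Letting $j\to\infty$, we obtain $\delta\ge d$. ∎

**Proposition 8.3.** *Every irreducible component $Z$ of $\operatorname{Spec}\mathbb T_{\mathfrak m}$ has dimension $\le d+1$.*

*Proof.* Let $J$ be the product of $\{\pm1\}$ and a pro-$p$ Iwahori subgroup, and let $\xi$ be an affine generic character trivial on $-1$. Compact induction of $\xi$ gives a simple supercuspidal representation. For $p=2$, its parameter is an irreducible representation of the Weil group [HO, Th. 1.1]. For $p$ odd, it is the sum of an irreducible representation of dimension $2g$ and a ramified quadratic character [Oi, Th. 1.1 and §5].

By Proposition 3.3, the eigensystems of type $(J,\xi)$ are Zariski dense in $Z$, and so are those of level $N$.

*Some $\lambda\in Z$ of type $(J,\xi)$ has $\rho_\lambda$ irreducible.* For $p=2$ this follows from (b) and (c). Suppose that it fails for an odd $p$. Then each of these $\rho_\lambda$ has a unique one-dimensional constituent, which is quadratic and ramified at $p$. There are finitely many such characters of $G_\Sigma$, so one of them, $\eta$, occurs on a dense subset of $Z$.

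A semisimple $\rho$ contains $\eta$ if and only if $\det(\rho(x)-\eta(x))=0$ for all $x\in\mathbf Z[G_\Sigma]$. This is a closed condition, so it holds at a point of level $N$. At such a point the Weil–Deligne representation at $p$ is trivial on inertia, a contradiction.

Fix such a $\lambda$, and put $\rho=\rho_\lambda$. Its restriction to $\mathbf Q(\mu_{p^\infty})$ is irreducible. Otherwise $\rho\simeq\rho\otimes\nu$ for a nontrivial character $\nu$ of $\mathbf Z_p^\times$ of order dividing $n$. For $p=2$ there is no such character. For $p$ odd, the local parameter admits no nontrivial self-twist, because it has a unique one-dimensional constituent.

Thorne's theorem [Th] gives the vanishing of the adjoint Bloch–Kato Selmer group of a polarizable regular algebraic cuspidal representation over a CM field $F$, provided its Galois representation is irreducible over $F(\mu_{p^\infty})$. Apply it after base change to an imaginary quadratic field ramified at a prime outside $\Sigma$. The representation $V=\mathfrak{so}(\rho)$ is a summand of that adjoint representation, so $H^1_f(\mathbf Q,V)=0$.

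The local components of a cuspidal representation of $\mathrm{GL}_n$ are generic, so $H^2(\mathbf Q_v,V)=0$ for all primes $v$ (cf. [Al, §1]). The quotient $H^1(\mathbf Q_v,V)/H^1_f(\mathbf Q_v,V)$ is therefore zero for $v\ne p$. For $v=p$, the Hodge–Tate weights are distinct, and this quotient has dimension $\dim V-g^2=d$. Hence $\dim H^1(G_\Sigma,V)\le d$.

A tangent vector to $\operatorname{Spec}\mathbb T_{\mathfrak m}[1/p]$ at $\lambda$ defines a first-order deformation of $\rho$, and is determined by it. This deformation is self-dual, hence orthogonal. The tangent space thus has dimension $\le d$, and $\dim Z\le d+1$. ∎

*Remarks.*

1) For $g=1$, the dimension $2$ was found by Nicolas and Serre [NS] when $p=2$ and $N=1$. For other primes and levels, Bellaïche and Khare [BK] and Deo [De] proved the lower bound, and equality under further hypotheses. They used the infinite fern of Gouvêa and Mazur. Medvedovsky [Me] obtained lower bounds from nilpotence estimates, and Proposition 6.2 plays a similar part here.

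2) The value of $\dim\mathbb T_{\mathfrak m}$ is the one predicted by Emerton [Em]. For $\mathrm{GL}_2$, see [Zh] and [OA]. For unitary groups, the fern gives lower bounds in characteristic $0$ ([Ch2], [HS]). Such bounds do not control $A_{\mathfrak m}$, since $\mathfrak a$ could a priori be much larger than $p\mathbb T$.

3) The comparison of (1) and (3) is the $p$-adic determinant method of Heath-Brown [HB], which descends from that of Bombieri and Pila.

## 9. The unobstructed case

Let $\kappa=\mathbb T/\mathfrak m$, and let $\bar\rho$ be the semisimple representation of $G_\Sigma$ attached to $\mathfrak m$.

**Theorem 9.1.** *Suppose that $p$ is odd, that $\bar\rho$ is absolutely irreducible, and that $H^2(G_\Sigma,\mathfrak{so}(\bar\rho))=0$. Then $\mathbb T_{\mathfrak m}$ is the universal orthogonal deformation ring of $\bar\rho$, and*
$$\mathbb T_{\mathfrak m}\simeq W(\kappa)[[x_1,\dots,x_{g(g+1)}]],\qquad A_{\mathfrak m}\simeq\kappa[[x_1,\dots,x_{g(g+1)}]].$$

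*Proof.* The eigenspaces of $\bar\rho(c)$ have dimensions $g$ and $g+1$. The Euler characteristic formula gives $\dim H^1(G_\Sigma,\mathfrak{so}(\bar\rho))=d$, so the deformation ring is $W(\kappa)[[x_1,\dots,x_d]]$.

The determinant over $\mathbb T_{\mathfrak m}$ comes from a representation [Ch1], which is self-dual and hence orthogonal. We obtain surjections
$$W(\kappa)[[x_1,\dots,x_d]]\to\mathbb T_{\mathfrak m},\qquad\kappa[[x_1,\dots,x_d]]\to A_{\mathfrak m}.$$
Their sources are domains of dimensions $d+1$ and $d$. By Theorem 8.1, both maps are injective. ∎

## 10. The case $p=2$, $N=1$

The constant function on $Y$ has Satake parameters $(\ell^{-g},\dots,\ell^g)$. By Proposition 3.3, it defines a maximal ideal $\mathfrak m_0$ of $\mathbb T$ whose residual representation is trivial. We call $\mathbb T_{\mathfrak m_0}$ the *Eisenstein component*.

The representations $\rho_\lambda$ belonging to $\mathfrak m_0$ factor through the maximal pro-$2$ quotient $\mathcal G$ of $G_{\{2\}}$. The Frattini quotient of $\mathcal G$ is $\mathrm{Gal}(\mathbf Q(\mu_8)/\mathbf Q)$, so $\mathcal G$ is topologically generated by $c$ and $s=\mathrm{Frob}_3$.

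Let $\widehat G$ be the split group $\mathrm{SO}_n$ over $\mathbf Z_2$. Let $\mathcal C\subset\widehat G$ be the schematic closure of the conjugacy class of involutions of trace $(-1)^g$ in the generic fibre. This class has dimension $d$.

The reduced special fibre $\overline{\mathcal C}$ is the whole variety $\{x:x^2=1\}$, and is geometrically irreducible. Indeed, in characteristic $2$ the isogeny $\mathrm{SO}_n\to\mathrm{Sp}_{2g}$ is bijective. If $x\in\mathrm{Sp}_{2g}$ satisfies $x^2=1$, the image of $x-1$ is isotropic, so $x$ lies in the unipotent radical of a Siegel parabolic subgroup. The variety of such $x$ is thus irreducible of dimension $\le d$. It contains $\overline{\mathcal C}$, which is nonempty (it contains $1$) and so has dimension $d$.

Let $B$ be the $\mathbf Z_2$-algebra of functions on $\mathcal C\times\widehat G$ generated by the coefficients of the characteristic polynomials of all words in the two variables. Let $\mathfrak n$ be its maximal ideal at the point $(1,1)$ of the special fibre, and $R$ its completion at $\mathfrak n$. Define $\overline B$ and $\overline R$ in the same way over $\mathbf F_2$, using $\overline{\mathcal C}$.

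**Lemma 10.1.** *The rings $R$ and $\overline R$ are noetherian domains, $\dim R\le d+1$, and $\overline R=(R/2R)_{\mathrm{red}}$.*

*Proof.* By [Do], $B$ is the image of the ring of invariants of $\mathrm{GL}_n^2$ under conjugation, so it is finitely generated. Let $\mathcal C'$ be the normalization of $\mathcal C$, and let $B'$ be the ring of $\widehat G$-invariant functions on $\mathcal C'\times\widehat G$. It is a normal domain containing $B$.

The morphism $\widehat G^2/\!/\widehat G\to\mathrm{GL}_n^2/\!/\mathrm{GL}_n$ is finite [Co]. By Seshadri's theorems [Ss], $B'$ is then finite over $B$, and $\mathcal C'\times\widehat G\to\operatorname{Spec}B'$ is surjective. In particular $(B/2B)_{\rm red}=\overline B$.

We claim that $B'$ has only one prime above $\mathfrak n$. Let $(x',y)$ be an $\overline{\mathbf F}_2$-point above $\mathfrak n$, with image $(x,y)\in\widehat G^2$. All words in $x,y$ are unipotent. They form a finite $2$-group, which lies in the unipotent radical of a Borel subgroup. A cocharacter therefore contracts $(x,y)$ to $(1,1)$. By finiteness, it contracts $(x',y)$ to a point of $\mathcal C'\times\{1\}$. Every invariant function is constant on $\mathcal C'\times\{1\}$, since this scheme has a dense orbit. This proves the claim.

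It follows that $B'\otimes_BR$ is the completion of an excellent normal local ring, hence a domain. It contains $R$, so $R$ is a domain. The variety $\overline{\mathcal C}$ also has a dense orbit, being an irreducible finite union of unipotent classes. The same argument shows that $\overline R$ is a domain, and hence that $\overline R=(R/2R)_{\rm red}$.

Finally, in characteristic $0$, take $y$ generic in a maximal torus and $x\in\mathcal C$ inverting that torus. The pair $(x,y)$ has finite centralizer. So the generic orbit has dimension $\dim\widehat G$, and $\dim B[1/2]\le d$. ∎

Evaluation at the pairs $(\rho_\lambda(c),\rho_\lambda(s))$ defines a homomorphism $B\to\mathbb T_{\mathfrak m_0}$ which maps $\mathfrak n$ into $\mathfrak m_0$. It extends to
$$\Psi:R\to\mathbb T_{\mathfrak m_0}.$$

**Theorem 10.2.** *For every $g\ge2$, the map $\Psi$ is an isomorphism. It induces an isomorphism $\overline R\simeq(A_{\mathfrak m_0})_{\mathrm{red}}$.*

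*Proof.* The words in $c$ and $s$ are dense in $\mathcal G$, and $R$ is compact, so $\Psi$ is surjective. Its source is a domain of dimension $\le d+1$, and its target has dimension $d+1$ by Theorem 8.1. Hence it is injective. Likewise $(A_{\mathfrak m_0})_{\rm red}$ is a quotient of dimension $d$ of the domain $\overline R$, which has dimension $d$. ∎

**Corollary 10.3.** *The ring $\mathbb T_{\mathfrak m_0}$ is a domain, and the scalar-valued cuspidal eigenforms of level $1$ belonging to $\mathfrak m_0$ are Zariski dense in $\operatorname{Spec}R$.*

**Corollary 10.4.** *Let $\rho:G_{\{2\}}\to\mathrm{SO}_{2g+1}(\overline{\mathbf Q}_2)$ be continuous, with pro-$2$ image and $\operatorname{tr}\rho(c)=\pm1$. There is a continuous homomorphism $\mathbb T_{\mathfrak m_0}\to\overline{\mathbf Z}_2$ which sends the characteristic polynomial of $s_\ell$ to that of $\rho(\mathrm{Frob}_\ell)$, for every odd prime $\ell$.*

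*Proof.* Since $\det\rho(c)=1$, the trace is $(-1)^g$. Evaluate $R$ at $(\rho(c),\rho(s))$ and apply the theorem. ∎

No condition at $2$ is imposed on $\rho$, which may be reducible, of finite image, or not Hodge–Tate.

*Remarks.*

1) By the isogeny used above, $\overline R$ is also the completed trace ring of the pairs $(x,y)\in\mathrm{Sp}_{2g}^2$ with $x^2=1$, in characteristic $2$. For $g=1$ this ring is $\mathbf F_2[[\operatorname{tr}y,\operatorname{tr}xy]]$. In that degree $\mathcal H$ is generated by the $T_\ell^2$, and squaring identifies the algebra $\mathbf F_2[[T_3,T_5]]$ of [NS] with $A$. Theorem 10.2 is thus the extension of that result, in the Galois-theoretic form given to it by Bellaïche [Be].

2) In any degree, adjoining the operators $T(\ell)$ of $\mathrm{GSp}_{2g}$ to the mod $2$ algebra gives a ring whose squares lie in $A$. Its spectrum and its dimension are unchanged.

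3) We have not determined whether $A_{\mathfrak m_0}$ is reduced for $g\ge2$.
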